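\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Fi}{\mathrm{Fi}}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\com}{\mathrm{Com}}
\newcommand{\Vn}{V^\natural}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ip}[2]{[\,#1\,|\,#2\,]}
\newcommand{\pf}{\noindent{\bf Proof:}\quad}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{mthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{$Y$-diagrams of Ising vectors and a presentation of the
Moonshine vertex operator algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

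\begin{document}
\maketitle

\begin{abstract}
We show that the Moonshine vertex operator algebra $\Vn$ is determined by
twelve Ising vectors and their inner products. Suppose that a positive definite
vertex operator algebra without weight one vectors contains Ising vectors
indexed by the nodes of the tree $Y_{443}$, with inner product $13/2^{10}$ for
adjacent nodes and $1/2^5$ for the other pairs. Then these vectors generate
$\Vn$. No assumption is made on the central charge, on rationality or on the
automorphism group.

The main step derives the spider relation of the Monster from positivity, by
way of the affine $E_6$, $E_7$ and $E_8$ diagrams. It also shows that the tree
$Y_{552}$ forces the group $3.\Fi_{24}$, and that $Y_{553}$ is the unique maximal
three-armed tree containing $E_6$ which can be realized by Ising vectors in
this way.
\end{abstract}

\tableofcontents

\section{Introduction}

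H\"ohn, Lam and Yamauchi \cite{HLY} showed that the $3$-transposition property
of the largest Fischer group follows from the way in which two Ising vectors can
lie in a vertex operator algebra (VOA). Their work belongs to a series on McKay's
observations, which attach the affine $E_8$, $E_7$ and $E_6$ diagrams to the
Monster $\M$, the Baby Monster $\B$ and the Fischer group $\Fi_{24}$. In this
article we take up the converse question: does information about pairs of
Ising vectors force these groups, and the VOA on which they act?

\paragraph{Ising vectors.}
Let $V$ be a real VOA with $V_0=\R\mathbf{1}$, $V_1=0$ and a positive definite
invariant bilinear form. We call such a VOA {\it compact of OZ-type}. Every Ising
vector $e\in V$ defines a Miyamoto involution $\tau_e$ \cite{M1}. By Sakuma's
theorem \cite{S}, a pair of Ising vectors has one of nine types, which are named
after the classes in McKay's $E_8$ observation. The types 2A and 3A are
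recognized by the inner products $1/2^5$ and $13/2^{10}$.

Let $\Gamma$ be a graph. A {\it $\Gamma$-configuration} in $V$ is a family of Ising
vectors $e_i$, indexed by the nodes of $\Gamma$, such that for $i\ne j$
\begin{equation}\label{eq:conf}
 (e_i|e_j)=\begin{cases}13/2^{10}&\text{if $i$ and $j$ are adjacent,}\\
 1/2^5&\text{otherwise.}\end{cases}
\end{equation}
The involutions $\tau_{e_i}$ then satisfy the Coxeter relations of $\Gamma$.

\paragraph{The $Y$-diagrams.}
We write $Y_{pqr}$ for the tree with a central node and three arms of $p$, $q$
and $r$ further nodes. The tree $Y_{553}$, with the labels used below, is
\[
\begin{array}{ccccccccccc}
 &&x_{21}&-&x_{32}&-&x_{43}&-&x_{54}&-&x_{65}\\
 &\diagup\\
 a&-&y_{21}&-&y_{32}&-&y_{43}&-&y_{54}&-&y_{65}\\
 &\diagdown\\
 &&z_{21}&-&z_{32}&-&z_{43}
\end{array}
\]
For $p,q,r\geq2$, let $\Y_{pqr}$ be the quotient of the Coxeter group of
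$Y_{pqr}$ by the {\it spider relation}
\begin{equation}\label{eq:spider}
 (a\,x_{21}x_{32}\,a\,y_{21}y_{32}\,a\,z_{21}z_{32})^{10}=1 .
\end{equation}
The Coxeter groups are infinite, but
$\Y_{552}\simeq3.\Fi_{24}$, $\Y_{533}\simeq2\times2.\B$ and
$\Y_{553}\simeq\Y_{443}\simeq2\times\M$ \cite{ATLAS,CNS,I1,I2,N}. The last
statement is the theorem of Ivanov and Norton. In group theory the spider relation
has to be imposed. For Ising vectors it holds automatically.

\begin{mthm}[Theorem \ref{thm:spider}]
Suppose that $Y_{pqr}$ contains $Y_{522}$ or $Y_{443}$. Then the Miyamoto
involutions of any $Y_{pqr}$-configuration in a compact VOA of OZ-type satisfy
the spider relation.
\end{mthm}

\paragraph{A presentation of the Moonshine VOA.}
Our principal result describes the Moonshine VOA $\Vn$ of \cite{FLM} by
generators and conditions on pairs of them, much as a simple Lie algebra is
described by its Dynkin diagram.

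\begin{mthm}[Theorem \ref{thm:main}]
Let $V$ be a compact VOA of OZ-type. Any $Y_{443}$-configuration in $V$ generates
a subalgebra isomorphic to $\Vn$, and this subalgebra is a tensor factor of $V$.
The VOA $\Vn$ contains $Y_{443}$-configurations, and the Monster permutes them
simply transitively.
\end{mthm}

Thus the central charge $24$, holomorphicity and the Monster symmetry are all
consequences of \eqref{eq:conf}. The setting of \cite{HLY}, in which many
3A-algebras share one $c=4/5$ Virasoro vector, is forced in the same way.

\begin{mthm}[Theorem \ref{thm:fischer}]
The Miyamoto involutions of a $Y_{552}$-configuration generate $3.\Fi_{24}$ on the
subalgebra which the configuration generates. The conjugates of its members form
$306936$ triples, and these generate 3A-algebras with a common $c=4/5$ Virasoro
vector.
\end{mthm}

Finally, the series of diagrams ends at the Monster.

\begin{mthm}[Theorem \ref{thm:max}]
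Let $p\geq q\geq r\geq1$ and $q\geq2$. There is a compact VOA of OZ-type with a
$Y_{pqr}$-configuration if and only if $p\leq5$ and $r\leq3$.
\end{mthm}

\paragraph{The affine diagrams.}
The trees $Y_{222}$, $Y_{331}$ and $Y_{521}$ are the affine diagrams of types
$E_6$, $E_7$ and $E_8$. A configuration on an affine diagram attaches an Ising
vector to every real root $\alpha+k\delta$, and this vector is periodic in $k$.
A long period makes the average over $k$ too short for the Gram matrix to be
positive. We show in this way that the period is at most $3$ for $E_6$, at most
$2$ for $E_7$, and equal to $1$ for $E_8$. These are the orders of the centres of
the simply connected Lie groups, and also the orders of the normal cyclic
subgroups in $3.\Fi_{24}$, $2.\B$ and $\M$. The spider relation is obtained by
comparing several affine diagrams inside one tree.

\paragraph{Earlier work.}
The characterizations of $\Vn$ by Dong, Griess and Lam \cite{DGL}, by Lam and
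Yamauchi \cite{LY1} and by Abe, Lam and Yamada \cite{ALY} start from a VOA of
central charge $24$ with further global hypotheses such as holomorphicity. We use
\cite{LY1} in our last step. Uniqueness theorems from local data are known for
two Ising vectors (see \cite{SY,JZ}) and for Ising vectors of $\sigma$-type
\cite{JLY}. Miyamoto \cite{M2} studied involutions of $\Vn$ related to the
$Y$-diagrams. Gram matrices have been used to bound groups of Miyamoto
involutions by Matsuo \cite{Ma} and by Franchi, Ivanov and Mainardis \cite{FIM}.

Our coordinates for roots, and the technique of identifying roots which give the
same involution, are those of Conway and Pritchard \cite{CP}. That other
relations can replace the spider relation goes back to \cite{CNS,CP}, and the
group theory in Proposition \ref{prop:522} is of this kind. The new point is that
such relations follow from \eqref{eq:conf}. We rely on the known structure of the
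groups $\Y_{pqr}$ and on the existence of $\Vn$, and we give no new construction
of either.

\paragraph{The organization of the paper.}
Section \ref{sec:2} recalls the facts on pairs of Ising vectors and attaches Ising
vectors to roots. Section \ref{sec:3} treats affine diagrams. The spider relation
is proved in Section \ref{sec:4}. In Section \ref{sec:5} we identify the Moonshine
VOA and then deduce the last two theorems.

\paragraph{Notation and Terminology.}
Throughout, $V$ is a compact VOA of OZ-type with conformal vector $\omega$, and
$\Vn$ is the compact real form of the Moonshine VOA. The form on $V$ is normalized
by $(\mathbf{1}|\mathbf{1})=1$, and we put
\[
 \ip{u}{v}=2^{10}(u|v).
\]
The product $u\cdot v=u_{(1)}v$ on $V_2$ is commutative and satisfies
$(u\cdot v|w)=(u|v\cdot w)$. An {\it Ising vector} is a Virasoro vector which
generates $L(\frac12,0)$. For $g\in\aut(V)$ we have $g\tau_eg^{-1}=\tau_{ge}$. Two
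Virasoro vectors of $V$ have non-negative inner product, and they generate
commuting subalgebras if it is zero \cite{M1}. Names of groups and conjugacy
classes follow \cite{ATLAS}.

\section{Ising vectors and Coxeter groups}\label{sec:2}

\subsection{Pairs of Ising vectors}

Two Ising vectors $e_0$, $e_1$ determine a sequence $(e_k)_{k\in\Z}$ with
$\tau_{e_k}e_l=e_{2k-l}$. One has $\tau_{e_k}=(\tau_{e_1}\tau_{e_0})^k\tau_{e_0}$.

\begin{thm}[\cite{S}; see also \cite{LYY,LY3,SY}]\label{thm:sakuma}
The sequence $(e_k)$ is periodic, and $\ip{e_k}{e_l}$ depends only on $k-l$. Let $N$
be the least period and $d=\frac1N\sum_{k=0}^{N-1}\ip{e_0}{e_k}$. Then the pair
$(e_0,e_1)$ has one of the following types.
\[
\begin{array}{c|ccccccccc}
 \text{\rm type}&\rm1A&\rm2A&\rm2B&\rm3A&\rm3C&\rm4A&\rm4B&\rm5A&\rm6A\\ \hline
 N&1&2&2&3&3&4&4&5&6\\
 \ip{e_0}{e_1}&256&32&0&13&4&8&4&6&5\\
 \ip{e_0}{e_2}&256&256&256&13&4&0&32&6&13\\
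 d&256&144&128&94&88&68&74&56&54
\end{array}
\]
Moreover:
\begin{enumerate}
\item[\rm(1)] In type {\rm2A}, $e_0\circ e_1:=e_0+e_1-4\,e_0\cdot e_1$ is an Ising
vector, and its Miyamoto involution is $\tau_{e_0}\tau_{e_1}$.
\item[\rm(2)] In type {\rm4B}, $32\,e_0\cdot e_1=e_0+e_1-e_2-e_3+e_0\circ e_2$.
\item[\rm(3)] In type {\rm3A}, the pair generates the 3A-algebra. This has a
distinguished $c=4/5$ Virasoro vector $u(e_0,e_1)$, fixed by all its automorphisms.
\item[\rm(4)] In type {\rm6A}, $\ip{e_0}{e_3}=32$ and $u(e_0,e_2)=u(e_1,e_3)$.
\end{enumerate}
\end{thm}

We call $N$ the {\it period} of the pair. The order of $\tau_{e_0}\tau_{e_1}$
divides $N$. If $N=2$ then $\tau_{e_0}e_1=e_1$, and if $N=3$ then
$\tau_{e_0}\tau_{e_1}e_0=e_1$. For every odd $N$, the vectors $e_0$ and $e_1$ are
conjugate under $\langle\tau_{e_0},\tau_{e_1}\rangle$.

We need three facts on triples of Ising vectors.

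\begin{lem}\label{lem:slide}
Let $(y,z)$ have type {\rm3A} and let $(x,z)$ have type {\rm2A}. Then $(x,y)$ does not
have type {\rm1A}, {\rm2B} or {\rm3C}.
\end{lem}

\pf
We have $x\ne y$, since $(x|z)\ne(y|z)$. If $(x,y)$ has period $2$, then
$\tau_y\tau_z$ maps $(x,y)$ to $(x,z)$. If it has period $3$, then
$\tau_x\tau_y\tau_z$ maps $(x,y)$ to $(y,z)$.
\qed

\begin{lem}[\cite{Ma}]\label{lem:matsuo}
Suppose that any two of $x$, $y$, $z$ form a pair of type {\rm2A} and that
$x\ne y\circ z$. Then $(x|y\circ z)=0$.
\end{lem}

\pf
The three vectors lie in the subalgebra fixed by $\tau_x$, $\tau_y$ and $\tau_z$, and
are of $\sigma$-type there. Matsuo proved that the Ising vectors of $\sigma$-type
in a compact VOA of OZ-type form a Fischer space of symplectic type. Its lines are
the triples $\{y,z,y\circ z\}$, and non-collinear points are orthogonal. So $x$,
$y$, $z$ span the plane formed by the six transpositions of $\mathrm{S}_4$. In this
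plane a point outside a line is collinear with exactly two of its points.
\qed

\begin{lem}\label{lem:4B}
Let $(e_0,e_1)$ have type {\rm4B}. Then at most one Ising vector forms a pair of type
{\rm2A} with each of $e_0,\dots,e_3$.
\end{lem}

\pf
Suppose that $x\ne e_0\circ e_2$ has this property. Lemma \ref{lem:matsuo} and
Theorem \ref{thm:sakuma}(2) give $(x|e_0\cdot e_1)=0$. On the other hand,
\[
 4\ip{x}{e_0\cdot e_1}=4\ip{x\cdot e_0}{e_1}=32+4-\ip{x\circ e_0}{e_1}.
\]
Hence $\ip{x\circ e_0}{e_1}=36$, which is not a value in Theorem \ref{thm:sakuma}.
\qed

\subsection{Ising vectors attached to roots}

Let $\Gamma$ be a finite simple graph. Its root lattice $Q(\Gamma)$ has a basis
$\alpha_i$ with $(\alpha_i,\alpha_i)=2$, $(\alpha_i,\alpha_j)=-1$ for adjacent nodes,
and $(\alpha_i,\alpha_j)=0$ otherwise. We identify nodes with these simple roots.
The Coxeter group $W(\Gamma)$ is generated by the simple reflections $s_i$. By a
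{\it root} we always mean a real root, that is, a conjugate of a simple root. The
reflection in a root $r$ is denoted by $s_r$.

\begin{lem}\label{lem:roots}
Let $(e_i)$ be a $\Gamma$-configuration in $V$.
\begin{enumerate}
\item[\rm(1)] The assignment $s_i\mapsto\tau_{e_i}$ defines an action of $W(\Gamma)$ on $V$.
\item[\rm(2)] There is a unique $W(\Gamma)$-equivariant map $r\mapsto e_r$ from roots to
Ising vectors with $e_{\alpha_i}=e_i$. We have $e_{-r}=e_r$, and $s_r$ acts as $\tau_{e_r}$.
\item[\rm(3)] The pair $(e_r,e_{r'})$ has type {\rm2A} if $(r,r')=0$, and type {\rm3A} if
$(r,r')=\pm1$.
\end{enumerate}
\end{lem}

\pf
For distinct nodes $i$, $k$ we have $\tau_{e_k}e_i=e_i$ if they are not adjacent, and
$\tau_{e_i}\tau_{e_k}e_i=e_k$ if they are adjacent. These equations imply the Coxeter
relations, which proves (1).

For (2) we must show that $w\alpha_i=\alpha_j$ implies $we_i=e_j$. By \cite{D} (see also
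\cite{BH}), such an element $w$ is a product of elementary moves, each of which takes
a simple root to a simple root. A move applied to $\alpha_i$ is either $s_k$ with $k$
not adjacent to $i$, which fixes $\alpha_i$, or $s_is_k$ with $k$ adjacent to $i$, which
maps $\alpha_i$ to $\alpha_k$. The equations above show that the moves have the same
effect on the Ising vectors. The other claims in (2) follow from $\tau_{e_i}e_i=e_i$.

In (3) the group $\langle s_r,s_{r'}\rangle$ is finite. It therefore lies in a finite
parabolic subgroup, and hence in one of rank $2$. As $\Gamma$ is simply laced, the
latter has type $A_1^2$ or $A_2$. So $(r,r')$ is conjugate, up to signs, to a pair of
simple roots.
\qed

\section{Configurations on affine diagrams}\label{sec:3}

In this section $\Delta$ is a simply laced affine Dynkin diagram with finite root
system $\Phi$ of rank at least $2$ and null root $\delta$. Its roots are the vectors
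$\alpha+k\delta$ with $\alpha\in\Phi$ and $k\in\Z$. We fix a $\Delta$-configuration in $V$.

For a root $r$, the reflection in $r+k\delta$ maps $r+l\delta$ to $-(r+(2k-l)\delta)$.
So $(e_{r+k\delta})_{k\in\Z}$ is the sequence of Theorem \ref{thm:sakuma} for the pair
$(e_r,e_{r+\delta})$. The group $W(\Delta)$ fixes $\delta$ and is transitive on roots,
so the type of this pair does not depend on $r$.

\begin{df}
The {\it type}, the {\it period} $N$ and the number $d$ of a $\Delta$-configuration
are those of the pairs $(e_r,e_{r+\delta})$, or equivalently of the pairs
$(e_r,e_{\delta-r})$.
\end{df}

\begin{lem}\label{lem:gram}
If $\Phi$ contains a subsystem $A_{m-1}$ with $m\geq4$, then $d\geq32+19(m-4)$.
If $\Phi$ contains a subsystem $D_m$ with $m\geq4$, then $d\geq32+38(m-4)$.
\end{lem}

\pf
For $\alpha\in\Phi$ put $\bar e_\alpha=\frac1N\sum_{k=0}^{N-1}e_{\alpha+k\delta}$, so that
$\bar e_{-\alpha}=\bar e_\alpha$. Lemma \ref{lem:roots}(3) gives
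\[
 \ip{\bar e_\alpha}{\bar e_\beta}=
 \begin{cases}d&\text{if }\beta=\pm\alpha,\\13&\text{if }(\alpha,\beta)=\pm1,\\
 32&\text{if }(\alpha,\beta)=0.\end{cases}
\]
Let $\alpha$ run over the positive roots of the subsystem. The Gram matrix of the
vectors $\bar e_\alpha$ is $(d-32)I-19A+32J$. Here $J$ is the all-one matrix, and $A$ is
the adjacency matrix of the relation $(\alpha,\beta)=\pm1$.

Write the positive roots as $\ve_i-\ve_j$ in type $A_{m-1}$ and as $\ve_i\pm\ve_j$ in type
$D_m$, with $1\leq i<j\leq m$. Choose real numbers $c_1,\dots,c_m$ with sum zero, not
all zero, and let $\varphi$ take the value $c_i+c_j$ on the roots with indices $i$, $j$.
Then $\varphi\ne0$ and $J\varphi=0$. Since
\[
 \sum_{k\ne i,j}\bigl((c_i+c_k)+(c_j+c_k)\bigr)=(m-4)(c_i+c_j),
\]
we have $A\varphi=(m-4)\varphi$ in type $A_{m-1}$ and $A\varphi=2(m-4)\varphi$ in type $D_m$.
The Gram matrix is positive semidefinite, and the inequalities follow.
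\qed

\begin{thm}\label{thm:affine}
The period of a $\Delta$-configuration satisfies
\[
 N=1\ \text{ for }\Phi=D_7,\,E_8;\qquad N\leq2\ \text{ for }\Phi=A_7,\,E_7;\qquad
 N\leq3\ \text{ for }\Phi=E_6.
\]
\end{thm}

\pf
We have $D_7\subset E_8$, $A_7\subset E_7$ and $A_5\subset E_6$. In the three cases
Lemma \ref{lem:gram} gives $d\geq146$, $d\geq108$ and $d\geq70$. By the table in Theorem
\ref{thm:sakuma}, it remains to exclude type 4B for $E_6$.

Let $r$, $r'$, $r''$ be the three end nodes of the affine $E_6$ diagram. The roots $r'$
and $r''$ are orthogonal to every $r+k\delta$. So the distinct Ising vectors $e_{r'}$ and
$e_{r''}$ form pairs of type 2A with every $e_{r+k\delta}$. By Lemma \ref{lem:4B},
$(e_r,e_{r+\delta})$ does not have type 4B.
\qed

\medskip
An additional node restricts the type in the other direction. Suppose that $\Delta$
is an induced subgraph of $\Gamma$. We call a node $v$ of $\Gamma$ outside $\Delta$ an
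{\it outer node} of $\Delta$ if it is adjacent to exactly one node $u$ of $\Delta$, and
$u$ has coefficient $1$ in $\delta$.

\begin{lem}\label{lem:outer}
If $\Delta$ has an outer node in $\Gamma$, then the restriction to $\Delta$ of a
$\Gamma$-configuration does not have type {\rm1A}, {\rm2B} or {\rm3C}. In particular,
$\Phi$ is not $D_7$ or $E_8$ when $\Gamma$ has a configuration.
\end{lem}

\pf
The root $\delta-u$ is orthogonal to $v$. Apply Lemma \ref{lem:slide} with
$x=e_{\delta-u}$, $y=e_u$ and $z=e_v$. The last claim follows from Theorem
\ref{thm:affine}.
\qed

\section{The spider relation}\label{sec:4}

\subsection{The $Y$-groups and their roots}

We use the following known results.

\begin{thm}[{\cite[pp.~232--233]{ATLAS}, \cite{CNS,I1,I2,N}}]\label{thm:Y}
The group $\Y_{422}$ contains the simple group $\mathrm{O}_8^+(3)$ with index $2$, and
\[
\begin{array}{lll}
 \Y_{222}\simeq3^5{:}W(E_6),&\Y_{532}\simeq2\times\Fi_{23},&\Y_{552}\simeq3.\Fi_{24},\\[2pt]
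 \Y_{333}\simeq2\times2^2.{}^2E_6(2),&\Y_{533}\simeq\Y_{433}\simeq2\times2.\B,&
 \Y_{553}\simeq\Y_{443}\simeq2\times\M,\\[2pt]
 \Y_{444}\simeq\M\wr2.
\end{array}
\]
\end{thm}

As in \cite{CP}, we realize $Q(Y_{pqr})$ as the lattice of vectors $(x;y;z\,|\,t)$. The
rows $x\in\Z^{p+1}$, $y\in\Z^{q+1}$ and $z\in\Z^{r+1}$ each have coordinate sum $t$, and the
bilinear form is
\[
 x\cdot x'+y\cdot y'+z\cdot z'-tt'.
\]
Zeros at the end of a row are omitted. Put $[ijk]=(\ve_i;\ve_j;\ve_k\,|\,1)$ and
$x_{ij}=(\ve_i-\ve_j;0;0\,|\,0)$, and define $y_{ij}$ and $z_{ij}$ in the same way. The
simple roots are $a=[111]$ and the vectors $x_{i+1,i}$, $y_{i+1,i}$, $z_{i+1,i}$. The
Coxeter group contains all permutations within each row. So every $[ijk]$ is a root,
and its inner product with $(x;y;z\,|\,t)$ is $x_i+y_j+z_k-t$.

The null roots of $Y_{222}$, $Y_{331}$ and $Y_{521}$ are
\begin{align*}
 \delta_6&=(1,1,1;\,1,1,1;\,1,1,1\,|\,3),\\
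 \delta_7&=(1,1,1,1;\,1,1,1,1;\,2,2\,|\,4),\\
 \delta_8&=(1,1,1,1,1,1;\,2,2,2;\,3,3\,|\,6).
\end{align*}
The highest roots of the two $E_8$ diagrams $Y_{421}$ and $Y_{412}$ are
\[
 \theta=(1,1,1,1,2;\,2,2,2;\,3,3\,|\,6),\qquad
 \theta'=(1,1,1,1,2;\,3,3;\,2,2,2\,|\,6).
\]
Applying first $s_{[511]}$ and then $s_{[522]}$, we map $\theta$ and $\theta'$ to
\begin{equation}\label{eq:rho}
 \rho=(1,1,1,1;\,1,1,2;\,2,2\,|\,4),\qquad
 \rho'=(1,1,1,1;\,2,2;\,1,1,2\,|\,4).
\end{equation}

Let $E$ be the lattice of type $E_6$ spanned by the nodes of $Y_{122}$, and let $E^*$ be
its dual. The affine Weyl group $W(Y_{222})$ is the semidirect product of $W(E_6)$ with
the group of translations $T_\mu$, $\mu\in E$, which act by
\begin{equation}\label{eq:T}
 T_\mu(v)=v+(v,\delta_6)\mu-\Bigl((v,\mu)+\tfrac12(\mu,\mu)(v,\delta_6)\Bigr)\delta_6 .
\end{equation}

\begin{lem}\label{lem:kernel}
The kernel of $W(Y_{222})\to\Y_{222}$ is $\{T_\mu\mid\mu\in3E^*\}$.
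\end{lem}

\pf
By Theorem \ref{thm:Y}, the quotient has order $3^5|W(E_6)|$ and is not solvable. The
kernel therefore has trivial image in $W(E_6)$, and it is an invariant sublattice of
$E$ of index $3^5$. The non-zero invariant sublattices are $nE$ and $3nE^*$, of index
$n^6$ and $3^5n^6$.
\qed

\subsection{The diagram $Y_{522}$}

\begin{prop}\label{prop:522}
The Miyamoto involutions of a $Y_{522}$-configuration satisfy the spider relation.
\end{prop}

\pf
The diagram contains the two affine $E_8$ diagrams $Y_{521}$ and $Y_{512}$. Both have
period $1$ by Theorem \ref{thm:affine}. Since $\theta=\delta_8-x_{65}$, and likewise for
$\theta'$, we get $e_\theta=e_{x_{65}}=e_{\theta'}$. Hence $e_\rho=e_{\rho'}$ by \eqref{eq:rho}. Put
\[
 \lambda=\rho-\rho'=(0;\,-1,-1,2;\,1,1,-2\,|\,0)\in E .
\]
Then $(\rho,\delta_6)=-1$, $(\rho,\lambda)=6$ and $(\lambda,\lambda)=12$. So \eqref{eq:T} gives
$T_\lambda\rho=\rho'$, and $T_\lambda$ fixes $e_\rho$. The inner products of $\lambda$ with the
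nodes of $Y_{122}$ are divisible by $3$. Thus $\lambda/3$ is a vector of norm $4/3$ in $E^*$,
and the conjugates of $\lambda$ under $W(E_6)$ span $3E^*$.

Let $\Omega$ be the set of vectors $v\in Q(Y_{322})$ with $(v,v)=2$ and $(v,\delta_6)=-1$.
It is invariant under $W(Y_{222})$ and contains $\rho$. Its elements are
\[
 x_{43}+\mu+\tfrac12(\mu,\mu)\delta_6=T_{-\mu}(x_{43}),\qquad\mu\in E .
\]
So $\Omega$ consists of roots and is a single orbit of translations. As translations
commute, $T_\lambda$ fixes $e_v$ for every $v\in\Omega$. By conjugation, so does every $T_\mu$
with $\mu\in3E^*$.

Let $Z$ be the image in $\aut(V)$ of the group of these $T_\mu$. Since $x_{43}$ and $x_{42}$
lie in $\Omega$, the group $Z$ fixes $e_{x_{32}}=\tau_{e_{x_{43}}}e_{x_{42}}$. It is normalized by
$W(Y_{222})$, so it fixes $e_r$ for every root $r$ of $Y_{222}$. It also fixes $e_{x_{54}}$,
because $x_{54}$ is orthogonal to $Y_{222}$. Hence $Z$ is central in the image $G$ of
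$W(Y_{422})$ in $\aut(V)$. In particular $W(E_6)$ acts trivially on $Z$. The vectors
$s_\alpha\mu-\mu$, with $\alpha$ a root of $E$ and $\mu\in3E^*$, span $3E$. So $Z$ is a quotient of
$3E^*/3E$, which has order $3$.

The group $G$ is generated by involutions, so $Z$ lies in its derived subgroup. It
follows that $Z$ is a quotient of the Schur multiplier of $G/Z$. By Lemma
\ref{lem:kernel}, $G/Z$ is a quotient of $\Y_{422}$. The Schur multiplier of
$\mathrm{O}_8^+(3)$ has order $4$ \cite{ATLAS}, so that of $G/Z$ is a $2$-group. Therefore
$Z=1$, which is the spider relation.
\qed

\subsection{The diagram $Y_{443}$}

We now fix a $Y_{443}$-configuration. This diagram has no affine $E_8$ subdiagram, and
our aim is to supply the missing node. The roots of $Y_{443}$ give further
configurations, in which some pairs of Ising vectors have types that are not
predicted by the lattice.

We call two roots a {\it $\delta_6$-pair} if, up to signs, they are conjugate to
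$(r,\delta_6-r)$ for a root $r$ of $Y_{222}$. We define {\it $\delta_7$-pairs} in the same way
using $Y_{331}$. The node $x_{43}$ is an outer node of $Y_{222}$, and $x_{54}$ is an outer node
of $Y_{331}$. Theorem \ref{thm:affine} and Lemma \ref{lem:outer} now show the following.
\begin{itemize}
\item The Ising vectors of every $\delta_7$-pair have type 2A.
\item The Ising vectors of the $\delta_6$-pairs all have type 2A, or all have type 3A.
\end{itemize}

\begin{lem}\label{lem:three}
The Ising vectors of a $\delta_6$-pair have type {\rm3A}.
\end{lem}

\pf
Suppose that they have type 2A. Put
\[
 b=\delta_7+x_{43}=(1,1,0,2;\,1,1,1,1;\,2,2\,|\,4),
\]
and consider the nine roots in the following graph.
\[
\begin{array}{ccccccccccccc}
 &&b&&&&&&[551]\\
 &&|&&&&&&|\\
 x_{43}&-&x_{32}&-&x_{21}&-&a&-&z_{21}&-&z_{32}&-&z_{43}
\end{array}
\]
Adjacent roots have inner product $-1$. Non-adjacent roots are orthogonal, except for
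the pairs $(b,x_{43})$, $(b,z_{32})$ and $(b,[551])$. The first of these is a $\delta_7$-pair.
The reflection $s_{[411]}$ fixes $z_{32}$ and $[551]$, and maps $b$ to
$b'=(1,1,0,1;\,0,1,1,1;\,1,2\,|\,3)$. We have
\begin{align*}
 b'+z_{32}&=(1,1,0,1;\,0,1,1,1;\,1,1,1\,|\,3),\\
 b'+[551]&=(1,1,0,1,1;\,0,1,1,1,1;\,2,2\,|\,4).
\end{align*}
Permuting the first two rows, we see that $(b,z_{32})$ is a $\delta_6$-pair and that
$(b,[551])$ is a $\delta_7$-pair.

Thus all non-adjacent pairs have type 2A, and the nine Ising vectors form a
configuration on the graph above. This graph is the affine $D_7$ diagram together with
the outer node $z_{43}$, which contradicts Lemma \ref{lem:outer}.
\qed

\begin{prop}\label{prop:extend}
The vector $e_\theta$ extends the $Y_{443}$-configuration to a $Y_{543}$-configuration, in
which it occupies the node $x_{65}$.
\end{prop}

\pf
We have $(\theta,x_{54})=1$, and $\theta$ is orthogonal to all other nodes except $y_{43}$ and
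$z_{32}$. It suffices to show that these two give pairs of type 2A.

The reflections $s_{[511]}$ and $s_{[522]}$ fix $y_{43}$, and $\rho=\delta_7-y_{43}$. So
$(\theta,y_{43})$ is a $\delta_7$-pair by \eqref{eq:rho}.

For $z_{32}$, put $h=\delta_6-z_{32}=(1,1,1;\,1,1,1;\,1,2\,|\,3)$. The roots
\begin{equation}\label{eq:chain}
 h,\quad x_{43},\quad x_{32},\quad x_{21},\quad a,\quad y_{21},\quad[512]
\end{equation}
form, in this order, a simple system of type $A_7$. Its highest root is
\[
 \theta_0=(1,1,1,1,1;\,2,2,1;\,2,3\,|\,5)=s_{[531]}\theta .
\]
The root $z_{32}$ is orthogonal to the five middle roots in \eqref{eq:chain}, and
$(z_{32},[512])=-1$. It forms a $\delta_6$-pair with $h$, whose Ising vectors have type 3A
by Lemma \ref{lem:three}. So the Ising vectors of $z_{32}$ and of the roots
\eqref{eq:chain} form a configuration on an octagon, which is the affine $A_7$ diagram.

The type of this configuration is the type of $(e_{\theta_0},e_{z_{32}})$. By Theorem
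\ref{thm:affine}, this pair has period at most $2$. Since $s_{[531]}$ fixes $z_{32}$, the same
holds for $(e_\theta,e_{z_{32}})$. Finally, $z_{21}$ is adjacent to $z_{32}$ and orthogonal to
$\theta$. Lemma \ref{lem:slide} shows that $(e_\theta,e_{z_{32}})$ has type 2A.
\qed

\medskip
Propositions \ref{prop:522} and \ref{prop:extend} together prove the main result of this
section.

\begin{thm}\label{thm:spider}
Suppose that $Y_{pqr}$ contains $Y_{522}$ or $Y_{443}$. Then the Miyamoto involutions of a
$Y_{pqr}$-configuration in $V$ generate a quotient of $\Y_{pqr}$.
\end{thm}

\section{The Moonshine VOA and the Fischer group}\label{sec:5}

\subsection{A configuration in $\Vn$}

We first collect what is needed about $\Vn$ and about framed VOAs.

\begin{thm}[\cite{FLM,DMZ,C,M1,Ho}]\label{thm:moon}
\begin{enumerate}
\item[\rm(1)] The VOA $\Vn$ is holomorphic of central charge $24$, and $\aut(\Vn)=\M$. It is
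generated by $\Vn_2$, which has dimension $196884$ and is spanned by Ising vectors. Its
conformal vector is a sum of $48$ mutually orthogonal Ising vectors.
\item[\rm(2)] All Ising vectors of the complexification lie in $\Vn$, and $e\mapsto\tau_e$ is a
bijection from them onto the class {\rm2A} of $\M$.
\item[\rm(3)] The Monster has nine orbits on pairs of Ising vectors. They are distinguished by
the class of $\tau_e\tau_f$, whose name is the type of $(e,f)$.
\end{enumerate}
\end{thm}

A simple VOA is {\it framed} if its conformal vector is a sum of mutually orthogonal
Ising vectors $f_1,\dots,f_n$. It is then rational and $C_2$-cofinite, and it has binary
structure codes $(C,D)$ with $C$ even and $C\subset D^\perp$ \cite{DGH}. The code $D^\perp$
consists of the words $\beta$ with $\prod_i\tau_{f_i}^{\beta_i}=1$.

\begin{thm}[\cite{LY1,LY2}]\label{thm:framed}
\begin{enumerate}
\item[\rm(1)] A framed VOA is holomorphic if and only if $C=D^\perp$. If $D^\perp$ is even, then
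a framed VOA with structure codes $(C,D)$ is contained in one with the same frame and
structure codes $(D^\perp,D)$.
\item[\rm(2)] A complex holomorphic framed VOA of central charge $24$ with trivial weight one
subspace is isomorphic to the Moonshine VOA.
\end{enumerate}
\end{thm}

The next statement is a direct consequence of the known structure of the $Y$-groups.

\begin{prop}\label{prop:exist}
The VOA $\Vn$ contains a $Y_{553}$-configuration.
\end{prop}

\pf
Consider the images of the nodes under $\Y_{553}\simeq2\times\M\to\M$. They are involutions,
and adjacent ones do not commute. All nodes are conjugate in the Coxeter group. So are all
adjacent pairs, and all non-adjacent pairs, as one sees by sliding along the tree with the
elements used in the proof of Lemma \ref{lem:slide}.

The node $x_{65}$ commutes with the nodes of $Y_{353}$. The nodes $x_{65}$ and $y_{65}$ commute
with those of $Y_{333}$, and the nodes $x_{54}$ and $x_{65}$ commute with those of $Y_{253}$. By
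Theorem \ref{thm:Y}, these three subdiagrams generate subgroups of $\M$ with composition
factors $\B$, ${}^2E_6(2)$ and $\Fi_{23}$. Each of these groups has order divisible by $17$.
The centralizers $2^{1+24}.\mathrm{Co}_1$ and $3\times\mathrm{Th}$ of elements of classes 2B
and 3C have order prime to $17$.

Hence the nodes lie in class 2A. The product $x_{65}y_{65}$ is not trivial, as only one of
its factors commutes with $x_{54}$, and so it lies in class 2A. The product $x_{54}x_{65}$
lies in class 3A. Theorem \ref{thm:moon} now gives the configuration.
\qed

\subsection{The presentation theorem}

\begin{thm}\label{thm:main}
Let $U$ be the subalgebra of $V$ generated by a $Y_{443}$-configuration. Then $U\simeq\Vn$
and $V\simeq U\otimes\com_V(U)$. The Monster acts simply transitively on the set of
$Y_{443}$-configurations in $\Vn$.
\end{thm}

\pf
Let $G$ be the image of $W(Y_{443})$ in $\aut(U)$, and let $\E$ be the set of Ising vectors
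$e_r$ attached to roots. It is a single $G$-orbit and generates $U$. In this proof we
regard Miyamoto involutions as automorphisms of $U$.

\medskip\noindent
{\bf Step 1: the group.}
The group $G$ is not abelian. By Theorems \ref{thm:spider} and \ref{thm:Y}, it is $\M$ or
$2\times\M$. By Proposition \ref{prop:extend}, the stabilizer of $e_\theta$ contains the group
generated by the nodes of $Y_{343}$, and this group has $\B$ as a composition factor. The
stabilizer lies in $C_G(\tau_{e_\theta})$, which must therefore be $2.\B$ or $2\times2.\B$. It
follows that the stabilizer contains the perfect group $2.\B$. It also contains
$\tau_{e_\theta}$, which lies outside $\M$ if $G=2\times\M$. So the stabilizer is the whole
centralizer.

Thus the centre of $G$ fixes every element of $\E$, and $G\simeq\M$. Moreover,
$e\mapsto\tau_e$ is a bijection from $\E$ onto the class 2A.

The same argument applies to the configuration in $\Vn$ obtained from Proposition
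\ref{prop:exist} by restriction to $Y_{443}$. The two maps $\Y_{443}\to G$ and
$\Y_{443}\to\aut(\Vn)$ have the same kernel, and we use them to identify $G$ with
$\aut(\Vn)$. We obtain an equivariant bijection $\iota$ from the Ising vectors of $\Vn$ onto
$\E$. It preserves Miyamoto involutions and maps one configuration to the other.

\medskip\noindent
{\bf Step 2: eight of the nine orbits.}
We claim that a pair $(e,f)$ in $\E$ has type $nX$ whenever $\tau_e\tau_f$ has class $nX\ne$ 3C.
By Theorem \ref{thm:moon}(3), the type depends only on the class. Since the elements of $\E$
are determined by their involutions, the period of $(e,f)$ is the order of $\tau_e\tau_f$.
This settles the classes 1A, 5A and 6A. The classes 2A and 3A are represented by pairs
of nodes.

For 2B, take four pairwise non-adjacent nodes. Among their Ising vectors we can choose
distinct $x$, $y$, $z$ such that $x$ differs from $t=y\circ z$. Then $(x|t)=0$ by Lemma
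\ref{lem:matsuo}. The involution $\tau_t=\tau_y\tau_z$ lies in class 2A, so there is $f\in\E$ such
that $\tau_t\tau_f$ has order $5$. The pair $(t,f)$ then has period $5$. Hence $t$ is conjugate
to $f$ under $G$, and $t\in\E$. So $(x,t)$ is a pair of type 2B in $\E$. Its class is 2A or
2B, and we have already excluded 2A.

The classes 4A and 4B have squares in 2B and 2A. Their types are therefore determined by
the value of $\ip{e_0}{e_2}$ in Theorem \ref{thm:sakuma}. This proves the claim.

\medskip\noindent
{\bf Step 3: the conformal vector.}
Pairs of class 3C have type 3C or 3A. In either case $(\iota e|\iota f)\geq(e|f)$ for all Ising
vectors $e,f\in\Vn$. Let $f_1,\dots,f_{48}$ be a frame of $\Vn$. By Step 2 the vectors $\iota f_i$
are mutually orthogonal, so their sum $\omega'$ is a Virasoro vector of central charge $24$.
The difference $\omega-\omega'$ is zero or a Virasoro vector. For every Ising vector $e\in\Vn$ we
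obtain
\[
 \tfrac14=(\omega|\iota e)\geq(\omega'|\iota e)=\sum_i(\iota f_i|\iota e)\geq\sum_i(f_i|e)=\tfrac14 .
\]
So equality holds throughout. Choosing $e$ with $\tau_e\tau_{f_1}$ of class 3C, we see that this
class has type 3C. Thus $\iota$ preserves all inner products, and $\dim U_2\geq196884$ by
Theorem \ref{thm:moon}(1). Furthermore, $\omega-\omega'$ is orthogonal to all of $\E$ and hence
commutes with $U$. So $\omega'$ is the conformal vector of $U$.

\medskip\noindent
{\bf Step 4: the identification.}
The VOA $U$ is compact, so its complexification $U_{\mathbb C}$ is simple. It is framed of
central charge $24$ by Step 3. The involutions $\tau_{\iota f_i}$ on $U$ satisfy the same relations
as the $\tau_{f_i}$ on $\Vn$. So the code $D^\perp$ is the same for both frames. It is even, because
$\Vn$ is holomorphic. By Theorem \ref{thm:framed}(1), $U_{\mathbb C}$ lies in a holomorphic
framed VOA $\tilde U$ with the same conformal vector.

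By Zhu's theorem \cite{Z}, the character of $\tilde U$ is $j-744+\dim\tilde U_1$. Hence
$\dim\tilde U_2=196884$, and Step 3 gives $\tilde U_2=(U_{\mathbb C})_2$. For $v\in\tilde U_1$ we have
$L(1)v=0$, since a framed VOA is self-dual. Therefore
\[
 2v=L(1)L(-1)v\in L(1)(U_{\mathbb C})_2\subset(U_{\mathbb C})_1=0 .
\]
So $\tilde U_1=0$, and $\tilde U$ is the complex Moonshine VOA by Theorem \ref{thm:framed}(2). It is
generated by its weight two subspace, so $U_{\mathbb C}=\tilde U$. The real form $U$ is generated
by Ising vectors, and Theorem \ref{thm:moon}(2) gives $U\simeq\Vn$.

\medskip
Since $U$ is holomorphic, $V$ is a direct sum of copies of $U$ as a $U$-module, and
$V\simeq U\otimes\com_V(U)$. Finally, consider two $Y_{443}$-configurations in $\Vn$. Each generates
$\Vn$ and so has trivial stabilizer. They define two epimorphisms $\Y_{443}\to\M$ with the same
kernel. All automorphisms of $\M$ are inner, so the two families of involutions are
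conjugate. By Theorem \ref{thm:moon}(2), so are the configurations.
\qed

\subsection{The Fischer group}

Next we show that the diagram $Y_{552}$ leads to the situation studied in \cite{HLY}.

\begin{thm}\label{thm:fischer}
Let $U$ be the subalgebra generated by a $Y_{552}$-configuration, and let $G\subset\aut(U)$ be
generated by its Miyamoto involutions. Then $G\simeq3.\Fi_{24}$. The $G$-orbit $\E$ of the
configuration consists of $920808$ Ising vectors, on which $O_3(G)$ has $306936$ orbits of
length $3$. These orbits generate 3A-algebras with the same distinguished $c=4/5$ Virasoro
vector.
\end{thm}

\pf
By Theorems \ref{thm:spider} and \ref{thm:Y}, $G$ is $\Fi_{24}$ or $3.\Fi_{24}$. The vector
$e=e_{x_{65}}$ is fixed by $\tau_e$ and by the nodes of $Y_{352}$. The latter generate a group with
composition factor $\Fi_{23}$. Hence $\tau_e$ maps to a transposition of $\Fi_{24}$, and the
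stabilizer of $e$ is the whole centralizer $C_G(\tau_e)\simeq2\times\Fi_{23}$. So $\E$ is in bijection
with the conjugacy class of $\tau_e$.

Suppose that $G=\Fi_{24}$. This group has rank $3$ on its transpositions. So the Gram matrix
of $\E$ for $\ip{\cdot}{\cdot}$ is $243I+13J+19A$, where $A$ is the adjacency matrix of the commuting
graph. This graph is strongly regular with parameters $(306936,31671,3510,3240)$ \cite{BV},
and $A$ has the eigenvalue $-81$. The Gram matrix then has the negative eigenvalue
$243-19\cdot81$, a contradiction. Thus $G\simeq3.\Fi_{24}$ and $|\E|=3\cdot306936$.

Write $O_3(G)=\langle\xi\rangle$. Every $\tau_e$ with $e\in\E$ inverts $\xi$. Two distinct commuting
transpositions lift to commuting involutions $\tau_e$, $\tau_f$ with $e,f\in\E$. Then
$\tau_e\tau_{\xi f}=\tau_e\tau_f\xi$ has order $6$, so $(e,\xi f)$ has type 6A. The even and the odd terms of
its sequence form the $\langle\xi\rangle$-orbits of $e$ and of $f$. By Theorem \ref{thm:sakuma}, these
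orbits generate 3A-algebras, and $u(e,\xi e)=u(f,\xi f)$. The commuting graph is connected, so
this vector is the same for all orbits.
\qed

\begin{rem}
Let $u$ be the common $c=4/5$ vector. In the terminology of \cite{HLY}, the $c=6/7$ Virasoro
vectors complementary to $u$ in these 3A-algebras are derived with respect to $u$. Their
$\sigma$-involutions are the restrictions of the $\tau_e$, $e\in\E$, to the commutant of $u$.
Theorem \ref{thm:fischer} determines the group and the common vector. Unlike Theorem
\ref{thm:main}, it does not assert that $U$ is unique as a VOA.
\end{rem}

\subsection{The maximal diagram}

\begin{thm}\label{thm:max}
Let $p\geq q\geq r\geq1$ and $q\geq2$. A $Y_{pqr}$-configuration exists in some compact VOA of
OZ-type if and only if $p\leq5$ and $r\leq3$.
\end{thm}

\pf
If $p\leq5$ and $r\leq3$, restrict the configuration of Proposition \ref{prop:exist}. If $p\geq6$,
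the affine $E_8$ diagram $Y_{521}$ has an outer node, and Lemma \ref{lem:outer} excludes a
configuration.

It remains to exclude $Y_{444}$. Let $U\simeq\Vn$ be generated by the nodes of $Y_{443}$, and let
$e$ be the Ising vector at the remaining node. By Theorem \ref{thm:main}, the algebra $V_2$ is
the direct sum of the ideals $U_2$ and $\com_V(U)_2$. The two components of $e$ are zero or
Virasoro vectors, and their central charges add up to $1/2$. A non-zero Virasoro vector of a
compact VOA has central charge at least $1/2$. As $e$ is not orthogonal to $U$, it lies in $U$.

The thirteen involutions therefore generate $\M$ on $U$. By Theorem \ref{thm:spider}, $\M$ would
be a quotient of $\Y_{444}\simeq\M\wr2$. This is impossible, since the only proper non-trivial
normal subgroup of $\M\wr2$ is $\M\times\M$.
\qed

\end{document}
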